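\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\CP{\mathbb{CP}}
\def\w{\omega} \def\a{\alpha} \def\b{\beta} \def\g{\gamma} \def\eps{\varepsilon}
\def\db{\bar\partial}

\begin{document}
\title[A Milnor--Wood obstruction to symplectic structures]{A Milnor--Wood obstruction to symplectic structures on $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed $4$--manifold with $b^+=2$ the Gromov norm restricts the cohomology classes of symplectic forms. Unlike Taubes' constraints, this restriction does not cut out a convex set. We use it to find a $4$--manifold with $b^+=2$ on which a class of positive square contains no symplectic form, although it is a convex combination of the classes of two deformation equivalent symplectic forms. This disproves the conjecture of Friedl and Vidussi on symplectic cones in the case $b^+>1$, and it shows that the inequalities coming from monopole classes do not determine the symplectic cone.
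\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ be a closed oriented $4$--manifold. Its \emph{symplectic cone} consists of the classes in $H^2(X;\R)$ which contain a symplectic form. Such a class has positive square. If $b^+>1$, then it also satisfies Taubes' linear inequalities \cite{Ta95}, one for each Seiberg--Witten basic class.

The cone was determined by Li and Liu \cite{LL01a} when $b^+=1$, and by Friedl and Vidussi \cite{FV12,FV13} for manifolds with a free circle action. In both cases the classes with a given canonical class are cut out of the set of classes of positive square by linear inequalities. Vidussi \cite{Vi03} showed that the basic classes do not always supply enough inequalities, and Li \cite[Section~3.3]{Li08} suggested that the monopole classes might. Friedl and Vidussi \cite[Section~3]{FV12} conjectured that the symplectic cone always consists of the non--degenerate classes in the cones on finitely many open top--dimensional faces of a polytope.

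Our main result, proved in Section \ref{sec:example}, says that in general there is no description of this kind.

\begin{theorem}\label{thm:example}
There is an aspherical $4$--manifold $X$ with $b^+=2$, finitely covered by a surface bundle over a surface, with the following properties.
\begin{enumerate}
\item On $X\#\overline{\CP}{}^2$ there are two deformation equivalent symplectic forms such that the segment between their classes contains a class of positive square which is not represented by any symplectic form.
\item On $X$ there are two deformation equivalent symplectic forms such that the segment between their classes contains a class of positive square which is not represented by any symplectic form deformation equivalent to them.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The cones on the open top--dimensional faces of a polytope are open, convex and disjoint, so a path in their union stays in one of them. Hence the conjecture of Friedl and Vidussi is false for $X\#\overline{\CP}{}^2$. (For rational surfaces, where $b^+=1$, the description in \cite{LL01a} can already involve infinitely many walls. Those walls are still hyperplanes.)
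\item The class in part (1) satisfies every linear inequality which holds for all symplectic forms with the given canonical class. This includes the inequalities coming from basic classes and monopole classes, on the manifold and on all its finite covers. In particular Li's suggestion fails as well.
\end{enumerate}
\end{remark}

The obstruction comes from the fundamental group. We denote by $\|u\|$ the Gromov seminorm \cite{Gr82} of the Poincar\'e dual of $u\in H^2(X;\R)$.

Suppose that $b^+=2$. Pick a positive definite plane $\Pi\subset H^2(X;\R)$ and write $v^+$ for the orthogonal projection of $v$ to $\Pi$. If $u^2\geq 0$, $v^2\geq 0$ and $u\cdot v<0$, then $u^+$ and $v^+$ are non--zero, and by the Cauchy--Schwarz inequality in $\Pi^\perp$ they lie on different rays. Let $v_s$, $s\in[0,1]$, be a path of non--zero classes with $v_s^2\geq 0$. We say that it \emph{passes} $u$ if
\[ u\cdot v_0<0,\qquad u\cdot v_1<0,\]
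and the path $v_s^+$ in $\Pi\setminus\{0\}$ has odd intersection number with the ray $\R_{>0}u^+$. This condition is open in $u$ and in the path. The space of positive definite planes is contractible, so the choice of $\Pi$ does not matter, and we may even let $\Pi$ depend on $s$.

\begin{theorem}\label{thm:mw}
Let $X$ be a $4$--manifold with $b^+=2$ and let $\w_s$ be a path of symplectic forms with canonical class $K$. Let $u\in H^2(X;\R)$ be a class with $u^2=0$ which is positive on all exceptional classes. If $[\w_s]$ passes $u$, then
\[ \|u\|\leq 4\,K\cdot u.\]
\end{theorem}

In Section \ref{sec:ball} we deduce an inequality for a single symplectic form, with no assumption on its deformation class. The ball of capacity $w$ is $\{z\in\mathbb{C}^2:\pi|z|^2\leq w\}$.

\begin{theorem}\label{thm:ball}
Let $(X,\w)$ be a minimal symplectic $4$--manifold with $b^+=2$ and $K^2>0$. Suppose that a ball of capacity $w>K\cdot[\w]$ embeds symplectically in $X$, and put $\eps=\sqrt{K^2\,([\w]^2-w^2)}$. Then
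\[ \|[\w]\|\leq 4\big(K\cdot[\w]+w\big)+\frac{12\,\eps\,(\eps+w)}{w-K\cdot[\w]}.\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item When $b^+=1$, wall crossing and Taubes' theorem \cite{Ta96} produce holomorphic curves in large classes; this is the basis of \cite{Bi97,Mc98,LL01a}. Wall crossing in families was developed by Li and Liu \cite{LL01b}, whose \emph{winding families} are spheres of symplectic forms on manifolds such as the K3 surface. Kronheimer \cite{Kr98} used families with boundary. A path which passes $u$ is a relative version of a winding family, and we will see that such paths exist on manifolds with $K^2>0$.
\item Kotschick \cite{Ko98} applied Kneser's inequality to Taubes' curve in the canonical class. We use the Gromov norm in the same way, but on curves whose classes approach the null cone.
\item The method needs $b^+=2$. It does not settle Li's question \cite[Section~4]{Li08} on the symplectic cone of minimal K\"ahler surfaces. We also do not know whether the class in Theorem \ref{thm:example}(2) contains a symplectic form from another deformation class.
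\end{enumerate}
\end{remark}

\noindent\textbf{Convention.} All $4$--manifolds are smooth, closed, connected and oriented, and symplectic forms induce the given orientation. Two symplectic forms are \emph{deformation equivalent} if they are joined by a smooth path of symplectic forms. An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. We identify $H_2$ with $H^2$ by Poincar\'e duality.

We use three standard properties of the Gromov seminorm (see \cite{Gr82,Wo71}). It does not increase under continuous maps. A class represented by a map from a surface of genus $g$ has seminorm at most $\max(0,4g-4)$. Finally, the Euler class $e$ of a representation $\pi_1(X)\to \mathrm{PSL}_2(\R)$ satisfies the Milnor--Wood inequality
\begin{equation}\label{equ:wood} 2\,|e\cdot u|\leq \|u\|.\end{equation}

\section{Holomorphic curves near the null cone}\label{sec:mw}

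\subsection{Outline of the proof of Theorem \ref{thm:mw}}

We reduce Theorem \ref{thm:mw} to two lemmas, which are proved in Sections \ref{sec:exist} and \ref{sec:norm}. Throughout this section $X$, $\w_s$, $K$ and $u$ are as in the theorem. We fix a generic smooth path $J_s$ of $\w_s$--compatible almost complex structures. By a \emph{$J_s$--curve in the class $A$} we mean a finite sum $\sum m_iC_i$ which represents $A$, where the $m_i$ are positive integers and the $C_i$ are distinct simple $J_s$--holomorphic curves with connected domains.

Since $b^+=2$, the manifold $X$ is neither rational nor ruled. By McDuff's theorems \cite{Mc90,Mc92} it therefore contains no embedded symplectic sphere of non--negative square, and distinct exceptional classes are orthogonal. In particular the set of exceptional classes is finite. It does not depend on $s$.

\begin{lemma}\label{lem:exist}
Let $A_j\in H^2(X;\Z)$ and $N_j\to\infty$ be such that $A_j/N_j\to u$ and $A_j^2-K\cdot A_j\to\infty$. Then for every large $j$ there is a $J_s$--curve in the class $A_j$ for some $s\in[0,1]$.
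\end{lemma}

\begin{lemma}\label{lem:norm}
Suppose that $A$ is non--negative on all exceptional classes and that there is a $J_s$--curve in the class $A$. Then $\|A\|\leq 2(A^2+K\cdot A)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mw}]
Among classes of square zero the hypotheses on $u$ are open and the conclusion is closed. As $b_2\geq 3$, no open subset of the null cone lies in a hyperplane. By Baire's theorem we may thus assume that $u$ lies in no rational hyperplane. By Kronecker's theorem the ray $\R_{>0}u$ is then dense in the torus $H^2(X;\R)/H^2(X;\Z)$.

Let $\eta>0$ and pick $v\in H^2(X;\R)$ with $2u\cdot v=K\cdot u+\eta$. We can find real numbers $N_j\to\infty$ and integral classes $A_j$ with $A_j-N_ju\to v$. Since $u^2=0$ we get
\[ \frac{A_j^2-K\cdot A_j}{N_j}\to\eta,\qquad \frac{A_j^2+K\cdot A_j}{N_j}\to 2K\cdot u+\eta.\]
For large $j$ the class $A_j$ is positive on the finitely many exceptional classes. The two lemmas give $\|A_j\|\leq 2(A_j^2+K\cdot A_j)$. Dividing by $N_j$ and taking the limit we obtain $\|u\|\leq 4K\cdot u+2\eta$. Now let $\eta\to 0$.
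\end{proof}

\subsection{Proof of Lemma \ref{lem:exist}}\label{sec:exist}

Write $A=A_j$ and let $\mathcal{A}$ be a Hermitian line bundle with first Chern class $A$. We use the metric $g_s$ defined by $\w_s$ and $J_s$. We denote by $\Pi_s\subset H^2(X;\R)$ the plane of self--dual harmonic forms, which contains $[\w_s]$, and by $A_s^+$ the projection of $A$ to $\Pi_s$.

We twist the canonical spin$^c$ structure by $\mathcal{A}$. Up to a constant rescaling, the Seiberg--Witten equations with Taubes' perturbation are
\begin{equation}\label{equ:sw}
\db_a\a+\db_a^*\b=0,\qquad F_a^{0,2}=\bar\a\b,\qquad i\Lambda F_a=r-|\a|^2+|\b|^2.
\end{equation}
Here $a$ is a unitary connection on $\mathcal{A}$, $\a\in\Omega^0(\mathcal{A})$ and $\b\in\Omega^{0,2}(\mathcal{A})$, and $\Lambda$ is contraction with $\w_s$. We regard both $s\in[0,1]$ and $r\geq 0$ as parameters.

\begin{claim}
If $j$ is large, then (\ref{equ:sw}) has no solution with $r=0$, and no solution with $s\in\{0,1\}$.
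\end{claim}

We recall the estimate of \cite{Ta95}, since we need to know that its constants do not depend on $A$. We have
\[ \db_a^2\a=F_a^{0,2}\a+\mathcal{N}(\partial_a\a),\qquad 2\db_a^*\db_a\a=\nabla_a^*\nabla_a\a-i\Lambda F_a\,\a,\]
where $\mathcal{N}$ is a multiple of the Nijenhuis tensor of $J_s$. Let $c>0$ bound $|\mathcal{N}|$ for all $s$. The first identity and the first two equations give
\[ \int|\db_a\a|^2=-\int\langle\db_a^2\a,\b\rangle\leq\int\big(c|\nabla_a\a||\b|-|\a|^2|\b|^2\big).\]
The second identity, the third equation and $\int i\Lambda F_a=2\pi A\cdot[\w_s]$ give
\[ 2\int|\db_a\a|^2=\int\big(|\nabla_a\a|^2+(r-|\a|^2)^2+(r-|\a|^2)|\b|^2\big)-2\pi r\,A\cdot[\w_s].\]
Combining the two we obtain
\[ 2\pi r\,A\cdot[\w_s]\geq\int\big(|\nabla_a\a|^2-2c|\nabla_a\a||\b|+r|\b|^2\big).\]
So a solution with $r\geq c^2$ forces $A\cdot[\w_s]\geq 0$. For $s\in\{0,1\}$ and large $j$ this is impossible, because $u\cdot[\w_s]<0$.

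Now let $r\leq c^2$ and let $s$ be arbitrary. The usual maximum principle bounds $|\a|^2+|\b|^2$ in terms of $c$, the scalar curvature of $g_s$, and the curvature of the canonical connection on the anticanonical bundle. Hence $|F_a^+|$, and with it $A_s^+$, is bounded independently of $A$ and $s$. On the other hand $A_s^+/N_j$ converges, uniformly in $s$, to the projection of $u$ to $\Pi_s$, which is non--zero. So for large $j$ there is no solution with $r\leq c^2$. This proves the claim.

We now fix $j$ so large that the claim holds, that $[\w_s]$ passes $A$, and that the complex index
\[ d=\tfrac12(A^2-K\cdot A)+\tfrac12(3-b_1(X))\]
of the Dirac operator is positive. (The definition of passing makes sense for all classes close to the ray of $u$, if we use the planes $\Pi_s$.)

\begin{claim}
For every sufficiently large $R$ there is an $s$ for which (\ref{equ:sw}) has a solution with $r=R$.
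\end{claim}

Suppose not. Then there is no solution over the boundary of $Q=[0,1]\times[0,R]$. Reducible solutions exist exactly at the zeros of
\[ \Phi(s,r)=\tfrac r2[\w_s]-2\pi A_s^+\in\Pi_s.\]
We compute the degree of $\Phi$ on $\partial Q$ by intersecting with the ray $\R_{>0}A_s^+$. On the sides $r=0$, $s=0$ and $s=1$ there is no intersection, since $\Phi\cdot A_s^+<0$ there. On the side $r=R$ the path $\frac2R\Phi$ is close to $[\w_s]$, so the intersection number is odd. Thus the degree is odd.

This contradicts the wall crossing argument of \cite{LL95,OT96,LL01b}, which in our setting runs as follows. Pick loops representing a basis of $H_1(X;\Z)$ modulo torsion, and consider only the solutions over $Q$ for which $a$ has trivial holonomy along these loops. Up to gauge equivalence they form a compact space, with exactly one reducible point over each zero of $\Phi$. After a small generic perturbation there is still no solution over $\partial Q$, the zeros of $\Phi$ are non--degenerate, the Dirac operator is onto at the reducible points, and the irreducible points form a manifold of dimension
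\[ (2d-1+b_1-b^+)+2-b_1=2d-1.\]
Each reducible point has a neighborhood which is a cone on $\CP^{d-1}$. Removing these cones leaves a compact manifold whose boundary consists of an odd number of copies of $\CP^{d-1}$. The Euler class $x$ of the base point fibration is defined on this manifold, and $x^{d-1}$ evaluates to $1$ modulo $2$ on each boundary component. This is impossible, and the claim follows.

We thus have solutions with parameters $(s_k,r_k)$, where $r_k\to\infty$, and we may assume that $s_k\to s$. Taubes' convergence theorem \cite[Theorem~1.3]{Ta96} says that a sequence of solutions with $r_k\to\infty$ gives rise to a holomorphic curve in the class $A$. Its estimates are uniform over compact families of compatible pairs $(\w,J)$, and we use it in this form, as in \cite{Kr98,LL01b}. It yields a $J_s$--curve in the class $A$. This proves Lemma \ref{lem:exist}.

\subsection{Proof of Lemma \ref{lem:norm}}\label{sec:norm}

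Let $C$ be a simple $J_s$--holomorphic curve whose domain has genus $g$. Since the path $J_s$ is generic, the index $2(g-1-K\cdot C)$ is at least $-1$, and hence at least $0$. The adjunction inequality says that $C^2+K\cdot C\geq 2g-2$, with equality only if $C$ is embedded. (See \cite{We18} for both facts.) It follows that $C^2\geq g-1$, and that $C$ is an exceptional sphere if $C^2<0$.

If $C^2\geq 0$, then $C$ is not an embedded sphere, so the even number $C^2+K\cdot C$ is non--negative. Therefore
\begin{equation}\label{equ:comp} \|C\|\leq\max(0,4g-4)\leq 2(C^2+K\cdot C).\end{equation}

We write the given curve as $B+F$, where $B=\sum m_iC_i$ with $C_i^2\geq 0$, and $F=\sum n_kE_k$ is a sum of distinct exceptional spheres. Spheres have seminorm zero. By (\ref{equ:comp}) and positivity of intersections we get
\[ \|A\|\leq 2\sum m_i(C_i^2+K\cdot C_i)\leq 2(B^2+K\cdot B).\]
The $E_k$ are orthogonal, $K\cdot E_k=-1$ and $A\cdot F\geq 0$. Hence
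\[ A^2+K\cdot A=B^2+K\cdot B+2A\cdot F+\sum(n_k^2-n_k)\geq B^2+K\cdot B.\]
This proves Lemma \ref{lem:norm}.

\section{Proof of Theorem \ref{thm:ball}}\label{sec:ball}

We apply Theorem \ref{thm:mw} to a path of forms on a blow--up of $X$. One end of the path comes from the ball and the other from the canonical class. Put
\[ \psi=[\w],\qquad n=K^2,\qquad k=K\cdot\psi,\qquad \delta=w-k,\qquad V=\psi^2-w^2.\]
Then $\delta>0$ by assumption, and $V>0$ since the closed ball has smaller volume than $X$.

By \cite[Theorem~0.2]{Ta96} the class $K$ is represented by an embedded symplectic surface, with components $Z_i$. In particular $k>0$. We have $K\cdot Z_i=Z_i^2$, so $Z_i$ has genus $Z_i^2+1$. As $X$ is minimal, $Z_i^2\geq 0$. Since $\sum Z_i^2=n$ we get
\begin{equation}\label{equ:normK} \|K\|\leq 4n.\end{equation}

Let $\widetilde X=X\#n\overline{\CP}{}^2$, with canonical class $\widetilde K=K+\sum E_l$. The $E_l$ are its only exceptional classes, since $X$ is minimal and neither rational nor ruled \cite{Mc92}. Consider
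\[ \mu=\psi-wE_1,\qquad \nu=K-\sum_{l=1}^nE_l.\]
Note that $\mu^2=V$, $\nu^2=0$ and $\mu\cdot\nu=-\delta$. Let $\ell$ be the broken line from $\mu$ to $\psi$ to $\nu$. It consists of non--zero classes of non--negative square.

\begin{claim}
There are paths of symplectic forms on $\widetilde X$ whose classes approximate $\ell$ uniformly.
\end{claim}

Blow up the given ball together with $n-1$ very small balls (see \cite{MP94}). The resulting class is close to $\mu$. Shrinking the large ball deforms it to a class $\psi'$ close to $\psi$. Next move the $n$ small balls so that $Z_i^2$ of them are centered on $Z_i$ and meet it in standard disks. This does not change the class. The proper transforms of the $Z_i$ are now disjoint symplectic surfaces of square zero with total class $\nu$. Inflation along them \cite{LM96} gives a path of symplectic forms in the classes $\psi'+\lambda\nu$, for all $\lambda\geq 0$. Dividing by $1+\lambda$ proves the claim.

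For $0<s<\delta/n$ we put
\[ t=\frac{V+2sk+ns^2}{2(\delta-ns)},\qquad u=\mu+t\nu+sK.\]
A direct computation gives
\[ u^2=0,\qquad u\cdot\nu=ns-\delta<0,\qquad u\cdot E_l>0,\]
\begin{equation}\label{equ:umu} u\cdot\mu=V-t\delta+sk=\tfrac12\big(V-ns(2t+s)\big).\end{equation}
The function $ns(2t+s)$ of $s$ increases from $0$ to $\infty$. Let $s_0$ be the point at which it equals $V$, and let $t_0$ be the corresponding value of $t$. Then $u\cdot\mu<0$ for $s>s_0$.

\begin{claim}
If $s>s_0$, then $\ell$ passes $u$.
\end{claim}

Pick a positive definite plane $\Pi\subset H^2(X;\R)\subset H^2(\widetilde X;\R)$ which contains $K$. Then $\mu^+=\psi^+$ and $\nu^+=K$. These two vectors are linearly independent: they are not on the same ray because $\mu\cdot\nu<0$, and not on opposite rays because $k>0$. The projection of $\ell$ is the segment from $\psi^+$ to $K$. It crosses the ray of $u^+=\psi^++(t+s)K$ once, transversally. This proves the claim.

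Passing is an open condition, so Theorem \ref{thm:mw} applies. Using the blow--down map we get
\[ \|\psi+(t+s)K\|\leq\|u\|\leq 4\widetilde K\cdot u=4(k+w+2nt+ns).\]
We let $s\to s_0$ and use (\ref{equ:normK}) to obtain
\[ \|\psi\|\leq 4(k+w)+12\,n(t_0+s_0).\]
By (\ref{equ:umu}) we have $ns_0^2\leq V$ and $t_0\delta=V+s_0k$. Since $\eps^2=nV$, this gives $ns_0\leq\eps$ and $nt_0\leq(\eps^2+\eps k)/\delta$. Hence $n(t_0+s_0)\leq\eps(\eps+w)/\delta$. This proves Theorem \ref{thm:ball}.

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

\subsection{Outline of the proof}

We need symplectic forms whose Gromov seminorm is large compared with their pairing with the canonical class. They are provided by the next lemma, which we prove in Sections \ref{sec:surface} and \ref{sec:surgery}.

\begin{lemma}\label{lem:X}
There is a $4$--manifold $X$ with $b^+=2$, finitely covered by a bundle of genus $3$ surfaces over a genus $4$ surface, together with classes $\theta,K_1,K_2\in H^2(X;\R)$, such that the following hold.
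\begin{enumerate}
\item $\theta^2=1$, $\theta\cdot K_i=0$, $K_i^2=0$ and $K_1\cdot K_2=4$.
\item Up to sign, $K_2$ is the Euler class of a representation $\pi_1(X)\to\mathrm{PSL}_2(\R)$.
\item Put $\psi_t=t\theta+5K_1-4K_2$. For some $R>14$ the classes $\psi_R$ and $\psi_{-R}$ contain deformation equivalent symplectic forms $\w_+$ and $\w_-$ with canonical class $K=K_1+K_2$.
\item A ball of capacity $5$ embeds in $(X,\w_+)$ and in $(X,\w_-)$.
\end{enumerate}
\end{lemma}

Note that $X$ is aspherical, and that
\[ K^2=8,\qquad \psi_t^2=t^2-160,\qquad K\cdot\psi_t=4,\qquad K_2\cdot\psi_t=20.\]

\begin{proof}[Proof of Theorem \ref{thm:example}]
We start with (1). Let $M=X\#\overline{\CP}{}^2$. Blowing up the two balls gives symplectic forms on $M$ in the classes $\psi_{\pm R}-5E$, with canonical class $K+E$. They are deformation equivalent: shrink one ball, follow a path from $\w_-$ to $\w_+$ with a small ball, and expand it to the other ball. We pick $t>0$ such that
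\[ 0<\eps:=\sqrt{8(t^2-185)}\leq\tfrac1{20}.\]
The class $\psi_t-5E$ has square $t^2-185>0$, and it lies between $\psi_{-R}-5E$ and $\psi_R-5E$. Suppose that it contains a symplectic form $\w'$, with canonical class $K'$.

We first determine $K'$. By Taubes \cite{Ta94,Ta95}, when $b^+>1$ the canonical class of a symplectic form is a basic class, and every other basic class has strictly smaller pairing with the form. So $K+E-K'$ is non--negative on both classes $\psi_{\pm R}-5E$, and hence on $[\w']$. The same theorem applied to $\w'$ now shows that $K'=K+E$.

By \cite{Ta96} (see also \cite{Li99}) the class $E$ is represented by an embedded $\w'$--symplectic sphere. We blow it down. We obtain a symplectic manifold $X'$ which contains a ball of capacity $5$. Under the identification $H^2(X';\R)=E^\perp=H^2(X;\R)$ its symplectic class is $\psi_t$ and its canonical class is $K$. Since $X$ is aspherical, every spherical class in $M$ is a multiple of $E$. Therefore $X'$ is minimal.

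We have $\pi_1(X')=\pi_1(M)=\pi_1(X)$, so $\pm K_2$ is also the Euler class of a representation of $\pi_1(X')$. Thus (\ref{equ:wood}) and Theorem \ref{thm:ball}, applied to $X'$ with $w=5$, give
\[ 40=2K_2\cdot\psi_t\leq\|\psi_t\|\leq 36+12\,\eps(\eps+5)<40.\]
This contradiction proves (1).

We turn to (2). Let $t>0$ with $160<t^2<166$, and suppose that a path of symplectic forms on $X$ joins $\w_-$ to a form in the class $\psi_t$. The class $h=5K_1+4K_2$ has square $160$ and is orthogonal to all the classes $\psi_{t'}$. Put
\[ \tau=\sqrt{160\cdot\tfrac{24}{25}},\qquad u_\pm=\psi_\tau\pm\tfrac15h.\]
Then $u_\pm^2=0$, and
\[ u_\pm\cdot\psi_{-R}=-\tau R-160<0,\qquad u_\pm\cdot\psi_t=\tau t-160<0.\]
We project to the plane spanned by $\theta$ and $h$. The path runs from $-R\theta$ to $t\theta$, and these two points are separated by the union of the rays through $\tau\theta\pm\frac15h$. So the path passes $u_+$ or $u_-$. There are no exceptional classes, so Theorem \ref{thm:mw} applies. But by (\ref{equ:wood}) we have, for either sign,
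\[ \|u_\pm\|\geq 2K_2\cdot u_\pm=40\pm 8>16\pm\tfrac{144}5=4K\cdot u_\pm.\]
This contradiction proves (2).
\end{proof}

\subsection{Symplectic forms on a complex surface}\label{sec:surface}

We first construct the forms on a complex surface $Y$ with $b^+=3$. It belongs to a family studied by Polizzi \cite{Po08}, but we verify what we need directly.

Let $C_1$ be the smooth projective curve of genus $3$ given by $y^2=x^7+x$, and let
\[ C_2=\{(p:q:z_0:z_1)\in\CP^3 : p^3+q^3=z_0^3,\ pq+z_0^2+z_1^2=0\}.\]
At a singular point of $C_2$ we would have $z_1=0$ and $p^3=q^3\neq 0$, and then $4p^6=z_0^6=-p^6$. So $C_2$ is a smooth canonical curve of genus $4$. Let $\zeta=e^{2\pi i/3}$. The group $G=S_3$ acts on the two curves, with generators
\begin{align*}
\sigma(x,y)&=(\zeta x,\zeta^2y), & \sigma(p:q:z_0:z_1)&=(\zeta p:\zeta^{-1}q:z_0:z_1),\\
\iota(x,y)&=(1/x,-y/x^4), & \iota(p:q:z_0:z_1)&=(q:p:z_0:z_1).
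\end{align*}
The involution $\iota$ has no fixed point on $C_1$, and $\sigma$ has no fixed point on $C_2$. So the diagonal action is free, and we put $Y=(C_1\times C_2)/G$. We identify forms on $Y$ with invariant forms on $C_1\times C_2$.

Let $K_i\in H^2(Y;\R)$ be the class defined by the canonical class of $C_i$. Then $K_i^2=0$ and $K_1\cdot K_2=4\cdot 6/6=4$. The product of the hyperbolic metrics, suitably scaled, gives a K\"ahler form $\kappa$ in the canonical class $K_1+K_2$.

Let $U$ be the two--dimensional irreducible representation of $G$. On $C_1$ the form $x\,dx/y$ is invariant, while $dx/y$ and $x^2dx/y$ span a copy of $U$. The holomorphic $1$--forms on $C_2$ are the products of linear forms with the Poincar\'e residue $\vartheta$, which is defined over $\R$ and transforms by the sign character. So $p\vartheta$ and $q\vartheta$ span a copy of $U$, while $z_0\vartheta$ and $z_1\vartheta$ transform by the sign character. Up to scale, $Y$ therefore has exactly one holomorphic $1$--form, and exactly one holomorphic $2$--form
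\[ \Omega=(p-x^2q)\,\frac{dx}{y}\wedge\vartheta.\]
Thus $b_1(Y)=2$ and $b^+(Y)=3$. Let $\Theta$ be the positive multiple of $\operatorname{Im}\Omega$ with $[\Theta]^2=1$.

The two pencils given by the copies of $U$ have no base points. They define
\[ f=(x^2,\,p/q):C_1\times C_2\to\CP^1\times\CP^1,\]
and the zero set $Z$ of $\Omega$ is the preimage of the diagonal $\Delta$. The map $f$ is equivariant, where $\sigma$ and $\iota$ act on both copies of $\CP^1$ by the rotations $z\mapsto\zeta^2z$ and $z\mapsto 1/z$. Let $\varpi_1,\varpi_2$ be the round area forms of area one on the two factors. Then $[f^*\varpi_i]=K_i$.

The form $\frac{19}4\varpi_1-\frac{17}4\varpi_2$ is positive on $T\Delta$. Consider the invariant function
\[ \varphi(z,z')=\frac{|z-z'|^2}{(1+|z|^2)(1+|z'|^2)}.\]
At points of $\Delta$ the form $i\partial\db\varphi$ is semipositive with kernel $T\Delta$. So for a large constant $C$ the form
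\[ \xi_0=\tfrac{19}4\varpi_1-\tfrac{17}4\varpi_2+C\,i\partial\db\varphi\]
is positive definite near $\Delta$. Hence $\xi=f^*\xi_0+\frac14\kappa$ is a closed $(1,1)$--form on $Y$ which represents $5K_1-4K_2$ and which is positive definite near $Z$.

For every real $(1,1)$--form $\eta$ we have
\[ (t\Theta+\eta)\wedge(t\Theta+\eta)=t^2\,\Theta\wedge\Theta+\eta\wedge\eta,\]
and $\Theta\wedge\Theta$ is positive outside $Z$. (For K\"ahler forms $\eta$ this is a familiar source of symplectic forms, cf.\ \cite{Dr99}.) It follows that, for all large $R$, the forms
\begin{equation}\label{equ:path}
\pm R\Theta+(1-\lambda)\xi+\lambda\kappa\quad(0\leq\lambda\leq 1),\qquad t\Theta+\kappa\quad(-R\leq t\leq R)
\end{equation}
are symplectic. They form a path from $-R\Theta+\xi$ to $R\Theta+\xi$ through $\kappa$. In particular their canonical class is $K_1+K_2$.

\subsection{Proof of Lemma \ref{lem:X}}\label{sec:surgery}

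We lower $b^+$ by one Luttinger surgery. Let $\g_i$ be the set of real points of $C_i$. Then $\g_1$ is the circle lying over $0\leq x\leq\infty$. The form $x\,dx/y$ does not change sign along it, so its period is non--zero. A point of $\g_2$ has a unique representative with $z_0^2+z_1^2=1$ and $p>0$. Here $q=-1/p$, and $p$ is determined by $p^3-p^{-3}=z_0^3$. So $\g_2$ is a circle, and $\iota$ acts freely on it, by $(z_0,z_1)\mapsto(-z_0,-z_1)$.

The torus $\g_1\times\g_2$ is preserved by $\iota$. Since $p/q$ is negative on $\g_2$, the torus is disjoint from $Z$ and from its images under $\sigma^{\pm1}$. Its image in $Y$ is thus an embedded surface $L$. As $L$ is totally real and $\Omega$ is real on it, $\Omega$ restricts to an area form on $L$. Hence $L$ is a torus and $[L]\neq 0$ in $H_2(Y;\R)$. The image $\g$ of $\g_1\times\{\mathrm{pt}\}$ is a simple closed curve in $L$, and it is non--zero in $H_1(Y;\R)$.

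Complex conjugation changes the signs of $\Theta$, $\xi$, $\kappa$ and $f^*\varpi_i$. So these forms vanish on $L$, and $L$ is Lagrangian for all the forms (\ref{equ:path}).

Pick Darboux balls for $\Theta$ and for $-\Theta$ in the complement of $Z\cup L$. By Moser's argument there is a $w_0>0$ such that, for all large $R$, the forms $\pm\Theta+\xi/R$ admit balls of capacity $w_0$ disjoint from $L$. We fix $R>14$ so large that this holds, that the forms (\ref{equ:path}) are symplectic, and that $Rw_0\geq 5$. Then the forms $\pm R\Theta+\xi$ admit balls of capacity $5$ disjoint from $L$.

By Weinstein's theorem with a parameter, we can pull back the forms (\ref{equ:path}) by an isotopy fixing $L$ so that they all agree with $\kappa$ on a neighborhood of $L$. We take this neighborhood disjoint from the two balls. In it we perform Luttinger surgery on $L$ along $\g$ with coefficient one (see \cite[Section~2.1]{ADK03}), and we call the result $X$. The path (\ref{equ:path}) induces a path of symplectic forms on $X$. Its endpoints $\w_\pm$ satisfy (4).

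Let $Y_0$ be the complement of the surgery region and let $m$ be the meridian of $L$. Since $[L]\neq 0$ we have $m=0$ in $H_1(Y_0;\R)=H_1(Y;\R)$. The meridian of the new core torus $L'\subset X$ is $m+\g$, which is non--zero in this group. Hence $b_1(X)=1$ and $[L']=0$ in $H_2(X;\R)$. The surgery preserves the Euler characteristic and the signature, so $b^+(X)=2$.

Because $[L']=0$, a class in $H^2(X;\R)$ is determined by its restriction to $Y_0$. A class on $Y$ which vanishes on $L$ has a representative with compact support in the interior of $Y_0$. It therefore determines a unique class on $X$ with the same restriction to $Y_0$. This correspondence is linear and preserves products. Applied to $[\Theta]$, $K_1$ and $K_2$ it gives classes $\theta$, $K_1$ and $K_2$ on $X$ which satisfy (1). The surgery does not change the forms on $Y_0$, so (3) holds as well.

The universal cover of $Y$ is a product of two hyperbolic planes. The action on the second factor is a representation $\rho:\pi_1(Y)\to\mathrm{PSL}_2(\R)$ with Euler class $\pm K_2$. It is trivial on $m$ and on $\g$. Its restriction to $\pi_1(Y_0)$ thus descends to $\pi_1(X)$. The Euler class of this representation agrees with $\pm K_2$ on $Y_0$, and hence on $X$. This proves (2).

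Finally, $m$ and $\g$ lift to closed curves in $C_1\times C_2$, so the $G$--cover of $Y_0$ extends to a cover of $X$. This cover is obtained from $C_1\times C_2$ by Luttinger surgery on the three tori $\sigma^j\g_1\times\sigma^j\g_2$ along their first factors. Such a surgery amounts to cutting along $C_1\times\sigma^j\g_2$ and regluing by a Dehn twist about $\sigma^j\g_1$ (cf.\ the example in \cite[Section~2.1]{ADK03}). The three circles $\sigma^j\g_2$ are disjoint, so the cover is a $C_1$--bundle over $C_2$. This proves Lemma \ref{lem:X}.

\medskip

Li \cite[Section~3.3]{Li08} also asked whether, for $b^+>1$, the class $\psi-wE$ on the blow--up is symplectic whenever $\psi$ is symplectic and $0<w^2<\psi^2$. Let $\psi_t$ be the class used in the proof of Theorem \ref{thm:example}(1). If it contains a symplectic form, then the answer to Li's question is negative. If it does not, then the conjecture of Friedl and Vidussi already fails for the aspherical manifold $X$. We expect the second alternative to hold, as a consequence of the following statement.

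\begin{conjecture}
Let $X$ be a $4$--manifold with $b^+>1$. Let $u$ be a class of square zero which is a limit of classes of symplectic forms with canonical class $K$. Then $\|u\|\leq 4K\cdot u$.
\end{conjecture}

\end{document}
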